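# Casson–Gordon signatures of arbitrary order and the 1-handles of rational homology balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a rational homology ball with boundary $Y$, and let $\varphi$ be a nontrivial character of $Y$ that extends over $W$. Aceto, Golla and Lecuona proved that $W$ needs at least $|\sigma(Y,\varphi)|-1$ handles of odd index. We prove that $\pi_1(W)$ needs at least $|\sigma(Y,\varphi)|$ generators, even if $W$ is only a topological manifold. This is sharp for every positive value of $|\sigma|$. The main step is to show that the Casson–Gordon ribbon inequality holds for all topological rational homology balls and characters of all orders. The same method shows that topologically homology cobordant lens spaces are diffeomorphic.

## 1. Introduction

Manifolds are compact, oriented and topological unless called smooth. Characters take values in $U(1)$.

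For a character $\varphi$ of a rational homology 3-sphere $Y$, let $\sigma(Y,\varphi)$ be the Casson–Gordon signature [CG], and put
$$\eta(Y,\varphi)=\dim_{\mathbb C}H^1(Y;\mathbb C_\varphi).$$
Both are extended additively to disjoint unions. If $(Y,\varphi)=\partial(W,\psi)$, then $\sigma(Y,\varphi)=\sigma^\psi(W)-\sigma(W)$, where $\sigma^\psi$ is the signature of the twisted Hermitian intersection form. The rank of a group is its least number of generators.

### Previous results

The best general handle bound in terms of $\sigma$ that I know is the following.

**Theorem (Aceto–Golla–Lecuona [AGL]).** *If $Y$ bounds a rational homology ball $W$ and $\varphi\neq1$ extends over $W$, then every handle decomposition of $W$ has at least $|\sigma(Y,\varphi)|-1$ handles of odd index.*

Later, Aceto, Daemi, Hom, Lidman and Park [ADHLP] used instantons to bound the number of 1-handles in smooth definite fillings of certain integral homology spheres. Those manifolds have no nontrivial characters.

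The ribbon argument of Casson and Gordon [CG] gives $|\sigma|\le 1+\eta$ when $\pi_1(Y)\to\pi_1(W)$ is onto. Without surjectivity their method needs characters of prime-power order. So does the work of Gilmer and Livingston [GL] on homology cobordisms and embeddings of lens spaces.

For *smooth* $W$, Fintushel–Stern [FS], Matić [Ma] and Ruberman [R] removed the prime-power restriction by Yang–Mills theory, under nondegeneracy and homological hypotheses. Smoothly homology cobordant lens spaces are diffeomorphic (see [DW]), and smoothly slice two-bridge knots are ribbon [L]. These proofs do not apply to topological manifolds. In that category, Miller [Mi] used twisted Alexander polynomials to treat some two-bridge knots that the prime-power signatures miss.

### New results

**Theorem A.** *Let $W$ be a topological rational homology 4-ball with boundary $Y$. Let $\varphi\ne1$ be a character of $Y$, of any order, that extends over $W$. Then*
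$$|\sigma(Y,\varphi)|\le 1+\eta(Y,\varphi)\tag{1}$$
*and*
$$\operatorname{rank}\pi_1(W)\ \ge\ \tfrac12\bigl(|\sigma(Y,\varphi)|+\eta(Y,\varphi)+1\bigr)\ \ge\ |\sigma(Y,\varphi)|.\tag{2}$$
*In particular, every handle decomposition of $W$ has at least $|\sigma(Y,\varphi)|$ handles of index one, however many 3-handles it has.*

The first inequality in (2) is an elementary refinement of the count in [AGL]. The substance is (1), which is a case of the next theorem.

**Theorem B.** *Let $W$ be a connected topological 4-manifold with $b_1(W)=b_2^+(W)=0$, whose boundary $Y=Y_1\sqcup\dots\sqcup Y_k$ consists of $k\geq1$ rational homology spheres. Let $\psi$ be a character of $W$ that is nontrivial on every $Y_i$, and put $\varphi=\psi|_Y$. Assume:*

$(*)$ *No character of $W$ agrees with $\psi$ on a nonempty proper collection of the $Y_i$ and is trivial on the others.*

*Then $\sigma(Y,\varphi)+\eta(Y,\varphi)\ge k-2$.*

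Condition $(*)$ is vacuous when $k=1$.

**Corollary C (sharpness).** *For every $r\ge1$ there is a pair $(Y,\varphi)$ with $\sigma(Y,\varphi)=r$ such that $\varphi$ extends over every rational homology ball bounded by $Y$, and the least number of 1-handles in such a ball is exactly $r$.*

**Corollary D.**

1. *Two lens spaces are topologically integral homology cobordant if and only if they are orientation-preservingly diffeomorphic.*
2. *For $p,p'>1$, the manifold $L(p,q)\#L(p',q')$ embeds locally flatly in $S^4$ if and only if $p$ is odd and $L(p',q')\cong-L(p,q)$.*

**Corollary E.** *If a two-bridge knot with double branched cover $L(m^2,q)$ is topologically slice, then $\sigma(L(m^2,q),\varphi)=\pm1$ for all $\varphi\neq1$ with $\varphi^m=1$.*

Eisermann and Lamm [EL] checked by computer that, for odd $m<5000$, this condition holds only for the known ribbon families. Given their computation, every topologically slice two-bridge knot of determinant less than $5000^2$ is ribbon. I do not prove their arithmetic conjecture for general $m$.

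### Method

As in [FS], we count reducible connections. We replace the instanton moduli space by a finite-dimensional model on a simplicial complex homotopy equivalent to $W$.

The curvature of an almost flat connection is asymptotically isotropic for the cup product. We can therefore discard the negative part of the flatness equation without creating new solutions nearby. I take the idea of halving an isotropic equation from the work of Borisov and Joyce on Calabi–Yau fourfolds [BJ]. A quaternionic argument replaces Donaldson's orientation theorem [D], and circle localization finishes the proof.

Sections 2–6 assume the hypotheses of Theorem B.

## 2. An index

Let $V$ be a local system of Euclidean spaces on $W$, and let $h^j$ denote the real dimension of $H^j$. The cup product gives a symmetric form on $H^2(W,Y;V)$, whose radical is the kernel of the map to $H^2(W;V)$. Let $b^\pm(V)$ be its positive and negative indices, and $\sigma(W;V)$ its signature. Define
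$$\delta(V)=h^1(W,Y;V)-h^2(W,Y;V)+b^-(V).$$

**Lemma 1.**

(a) $\delta(V)=b^-(V)+h^0(W;V)-h^1(W;V)-\chi(W)\operatorname{rk}V$.

(b) $2\delta(V)=h^0(Y;V)-h^1(Y;V)-\chi(W)\operatorname{rk}V-\sigma(W;V)$.

(c) *$\delta(V)$ depends only on the isometry class of $V|_Y$.*

*Proof.* We omit $V$ from the notation. Duality gives
$$\chi(W)\operatorname{rk}V=-h^1(W,Y)+h^2(W,Y)-h^1(W)+h^0(W),$$
which is (a). The exact sequence of the pair, cut off at the image of $H^2(W,Y)\to H^2(W)$, gives
$$\delta=h^0(Y)-h^1(Y)-h^0(W)+h^1(W)-b^+.$$
Adding this to (a) gives (b).

For a closed connected 4-manifold $X$ we have $\sigma(X;V)=\sigma(X)\operatorname{rk}V$. If $X$ is smooth, this is the Atiyah–Singer theorem for a flat bundle. In general, $X\#X$ has zero Kirby–Siebenmann invariant, so it becomes smoothable after connected sum with copies of $S^2\times S^2$ [FQ, §8.6]. The formula for $X$ follows by additivity.

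If $V|_Y\cong V'|_Y$, glue $V$ and $V'$ over the double of $W$, which has signature zero. Novikov additivity gives $\sigma(W;V)=\sigma(W;V')$. Now (c) follows from (b). ∎

Our hypotheses give $\chi(W)=2-k+b_2(W)$ and $\sigma(W)=-b_2(W)$. Hence (b) gives
$$\delta(\mathbb R)=k-1,\qquad \delta(\mathbb C_\psi)=k-2-\eta(Y,\varphi)-\sigma(Y,\varphi)=:2e.\tag{3}$$
The number $e$ is an integer, because each term in the definition of $\delta(\mathbb C_\psi)$ is even. **Theorem B asserts that $e\le0$.**

### Simplicial cochains

Compact manifolds have finite homotopy type [We]. Using a mapping cylinder, choose a finite simplicial pair $(K,J)\simeq(W,Y)$, with $J=J_1\sqcup\dots\sqcup J_k$. Order its vertices, and choose a relative cycle $z=\sum z_\Delta\Delta$ representing the fundamental class. Let $c_j$ be the number of $j$-simplices not in $J$, and put $c=c_2-c_1+c_0$.

A *labelling* with values in a group assigns an element $g_{uv}$ to each oriented edge, with $g_{vu}=g_{uv}^{-1}$. We set $g_{vv}=1$. The labelling is *flat* if $g_{uv}g_{vw}=g_{uw}$ on every triangle.

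For a Euclidean space $V$, let $C^j(V)=V^{c_j}$ be the Euclidean space of cochains vanishing on $J$. An $O(V)$-labelling $g$ defines a map $d_g:C^2(V)\to C^3(V)$ and a quadratic form $Q_g$ on $C^2(V)$:
$$(d_gx)_{0123}=g_{01}x_{123}-x_{023}+x_{013}-x_{012},$$
$$Q_g(x)=\sum_{\Delta=[01234]}z_\Delta\langle x_{012},g_{02}x_{234}\rangle .$$

If $g$ is flat, it defines a local system $V_g$. Then $d_g$ is the coboundary, and $Q_g$ computes the cup square on cocycles. So $Q_g|_{\ker d_g}$ has negative index $b^-(V_g)$. Taking the Euler characteristic of $C^0\to C^1\to\ker d_g$ gives
$$\nu(g):=\operatorname{rk}d_g+b^-(V_g)=c\dim V+\delta(V_g).\tag{4}$$

**Lemma 2.** *For flat $g$, the form $Q_g(x)-N|d_gx|^2$ has negative index at most $\nu(g)$. On a compact family of flat labellings with $\nu$ constant, equality holds throughout the family for large $N$. The sums of the negative eigenspaces then form a vector bundle.*

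*Proof.* If the form is negative definite on $E$, then $Q_g$ is negative definite on $E\cap\ker d_g$. This subspace has codimension at most $\operatorname{rk}d_g$ in $E$, which proves the upper bound.

Conversely, let $E$ be the sum of $(\ker d_g)^\perp$ and a maximal $Q_g$-negative subspace of $\ker d_g$. It has dimension $\nu(g)$. Every unit vector $x\in E$ has $d_gx\ne0$ or $Q_g(x)<0$. By compactness of the unit sphere, the form is negative definite on $E$ for large $N$. This persists for nearby $g$ and larger $N$, so one $N$ works for the whole family.

Finally, the $\nu$-th eigenvalue is everywhere negative and the next is everywhere nonnegative. This gap makes the spectral projection continuous. ∎

## 3. The space of connections

Represent $\psi$ by a flat $U(1)$-labelling. For a line $\ell\subset\mathbb C^2$, let $\theta^\ell_{uv}\in U(2)$ act as $\psi_{uv}$ on $\ell$ and as $1$ on $\ell^\perp$. Put $\ell_+=\mathbb C\oplus0$, $\ell_-=0\oplus\mathbb C$, and $\theta=\theta^{\ell_+}=\operatorname{diag}(\psi,1)$.

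Choose a set $T$ of edges outside $J$ that becomes a spanning tree when each $J_i$ is collapsed to a point. It has $c_0+k-1$ edges.

Let $\mathcal A$ be the space of tuples consisting of lines $\ell_1=\ell_+,\ell_2,\dots,\ell_k$ and a $U(2)$-labelling $a$ such that
$$\det a_{uv}=\psi_{uv},\qquad a=\theta^{\ell_i}\text{ on }J_i,\qquad a=\theta\text{ on }T.$$
We denote such a tuple simply by $a$. The coordinates $a_{uv}\theta_{uv}^{-1}$ on the remaining edges give
$$\mathcal A\cong(\mathbb{CP}^1)^{k-1}\times SU(2)^n,\qquad n=c_1-c_0-k+1.$$

The flat labellings form a compact real algebraic set $R\subset\mathcal A$. Let $R_0$ be its component containing $\theta$. It is a connected compact polyhedron, open and closed in $R$. Near $R$ define the curvature
$$F(a)\in C^2(\mathfrak{su}(2)),\qquad F(a)_{uvw}=\log(a_{uv}a_{vw}a_{wu}).$$
Its zero set is $R$.

The circle acts on $\mathcal A$ through $\operatorname{diag}(\lambda,1)$, moving the lines and conjugating the labels. The map $F$ is equivariant, and $R_0$ is invariant. A point is fixed exactly when all its labels are diagonal and every $\ell_i$ is $\ell_+$ or $\ell_-$. Let $Z\cong(S^1)^n$ be the fixed component on which every $\ell_i=\ell_+$.

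*Every fixed point in $R$ lies in $Z$.* Indeed, its upper-left entries define a character of $W$. This character equals $\psi$ on those $Y_i$ with $\ell_i=\ell_+$, including $Y_1$, and is trivial on the others. By $(*)$ there are no others.

## 4. The negative bundle and its orientation

Let
$$\mathbb H=\left\{\begin{pmatrix}x&y\\-\bar y&\bar x\end{pmatrix}\right\},\qquad \langle X,X'\rangle=\tfrac12\operatorname{tr}(XX'^*),\qquad \mathbf i=\operatorname{diag}(i,-i).$$
Write $\mathbb H=\mathbb C\oplus\mathbb C\mathbf j$ for the splitting into diagonal and off-diagonal matrices. Then $\mathfrak{su}(2)=\mathbb R\mathbf i\oplus\mathbb C\mathbf j$. The circle acts trivially on $\mathbb R\mathbf i$. It acts with weight one on $\mathbb C\mathbf j$, with complex structure given by left multiplication by $\mathbf i$.

For $a,b\in\mathcal A$ define
$$g(a,b)_{uv}X=a_{uv}Xb_{uv}^{-1}.$$
Since $\det a_{uv}=\det b_{uv}$, this is an $O(\mathbb H)$-labelling. It is flat if $a,b\in R$.

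On each $J_i$, both $a$ and $b$ are conjugate to $\theta$ by constant elements of $SU(2)$. So on the boundary, $g(a,b)$ is isometric to $\mathbb R^2\oplus\mathbb C_\psi$. By Lemma 1(c) and (4), $\nu(g(a,b))$ is constant on $R_0\times R_0$.

Fix $N$ as in Lemma 2, and put
$$B_{a,b}(x)=Q_{g(a,b)}(x)-N|d_{g(a,b)}x|^2.$$
The negative eigenspaces form a bundle $\mathcal E$ over $R_0\times R_0$, with fibres in $C^2(\mathbb H)$.

If $g(a,b)$ preserves an orthogonal splitting of $\mathbb H$, then $\mathcal E_{a,b}$ splits accordingly. Each summand has the dimension given by (4), because that number is an upper bound for each summand and the totals agree. We use this in two cases.

* On the diagonal, $\mathbb H=\mathbb R\oplus\mathfrak{su}(2)$ gives $\mathcal E_{a,a}=E^0\oplus E_a$. Here $E^0\subset C^2(\mathbb R)$ is independent of $a$, and $E$ is a bundle over $R_0$.
* For $\mu,\mu'\in R_0\cap Z$, the splitting $\mathbb H=\mathbb C\oplus\mathbb C\mathbf j$ gives $\mathcal E_{\mu,\mu'}=\mathcal E'_{\mu,\mu'}\oplus\mathcal E''_{\mu,\mu'}$. The local system with fibre $\mathbb C\mathbf j$ restricts to $\mathbb C_\psi$ on $J$.

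By (3), (4) and Lemma 1(c),
$$\dim E^0=c+k-1,\qquad\dim_{\mathbb C}\mathcal E''_{\mu,\mu'}=c+e.\tag{5}$$
For $\mu\in R_0\cap Z$ we have $E_\mu=E^0\mathbf i\oplus\mathcal E''_{\mu,\mu}$.

**Lemma 3.** *There are orientations of the bundle $E$ and the vector space $E^0\mathbf i$ such that, for every $\mu\in R_0\cap Z$, the orientation of $E_\mu$ is the sum of that of $E^0\mathbf i$ and the complex orientation of $\mathcal E''_{\mu,\mu}$.*

*Proof.* Let $\mu\in R_0\cap Z$. Left multiplication by $\mathbf i$ is an isometry commuting with $g(\mu,b)$ for every $b$. It therefore makes $\mathcal E|_{\{\mu\}\times R_0}$ a complex bundle, with an orientation $o_L$. Likewise, right multiplication by $\mathbf i$ gives an orientation $o_R$ of $\mathcal E|_{R_0\times\{\mu\}}$.

The two slices through $(\theta,\theta)$ generate $\pi_1(R_0\times R_0)$. Hence $\mathcal E$ is orientable. Choose the orientation $o$ that equals $o_L$ at $(\theta,\theta)$.

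Left and right multiplication by $\mathbf i$ agree on $\mathbb C$ and are opposite on $\mathbb C\mathbf j$. By (5),
$$o_L=(-1)^{c+e}o_R\quad\text{at every }(\mu,\mu')\in(R_0\cap Z)^2.$$

Moving along $\{\theta\}\times R_0$ shows that $o=o_L=(-1)^{c+e}o_R$ at $(\theta,\mu)$. Moving next along $R_0\times\{\mu\}$ shows that $o=(-1)^{c+e}o_R=o_L$ at $(\mu,\mu)$.

Thus $o$ is the left complex orientation on
$$\mathcal E_{\mu,\mu}=(E^0\oplus E^0\mathbf i)\oplus\mathcal E''_{\mu,\mu}$$
for every $\mu$. Restrict to the diagonal and split off the constant summand $E^0$, with a fixed orientation. ∎

## 5. Curvature is asymptotically isotropic

Write $d_a,Q_a,B_a$ for the objects associated with $g(a,a)$ on $C^2(\mathfrak{su}(2))$.

**Lemma 4.** *Let $b\in\mathcal A\setminus R$ run through a sequence converging to $a\in R$. Put $\varepsilon=|F(b)|$, and suppose that $F(b)/\varepsilon\to f$. Then $d_af=0$ and $Q_a(f)=0$. In particular, $B_a(f)=0$.*

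*Proof.* We interpolate $b$ by a piecewise smooth connection and apply the Chern–Simons identity.

**Step 1: normalization on $J$.** Choose elements $\rho_i\in SU(2)$, tending to $1$, that carry the line $\ell_i$ of $b$ to that of $a$. Put $\rho_v=\rho_i$ for $v\in J_i$, and $\rho_v=1$ at the other vertices. Replace $b_{uv}$ by $\rho_ub_{uv}\rho_v^{-1}$. This preserves $\varepsilon$, $f$ and the convergence to $a$. Now $b=a$ on $J$. The condition on $T$ may be lost, but it is not used in this proof.

**Step 2: a connection.** The labelling $a$ defines a flat $\mathbb C^2$-bundle over $K$. Regard $b_{uv}$ as a map from the fibre at $v$ to the fibre at $u$.

Over a simplex $\Delta$, use a parallel unitary trivialization. In it $a_{ij}=1$ and $b_{ij}\to1$ for all vertices $i,j$ of $\Delta$. Moreover,
$$P_{vij}:=b_{vi}b_{ij}b_{jv}=1+\varepsilon f_{vij}+o(\varepsilon),$$
where $f_{vij}$ is alternating in its three indices.

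Let $t_i$ be the barycentric coordinates, and set
$$\gamma_i=\sum_jt_jb_{ij},\qquad\alpha=\sum_it_i\,\gamma_i^{-1}d\gamma_i .$$
The matrices $\gamma_i$ tend to $1$ with all derivatives, so they are eventually invertible. The formula for $\alpha$ is compatible with restriction to faces and with changes of parallel trivialization. It therefore defines a piecewise smooth 1-form on $K$ with values in the endomorphisms of the flat bundle. It vanishes on $J$.

Let $\Omega=d\alpha+\alpha\wedge\alpha$. Then
$$\operatorname{tr}(\Omega\wedge\Omega)=d\operatorname{tr}\bigl(\alpha\wedge d\alpha+\tfrac23\alpha\wedge\alpha\wedge\alpha\bigr).$$
Since $\partial z$ lies in $J$, Stokes' theorem gives
$$\int_z\operatorname{tr}(\Omega\wedge\Omega)=0.\tag{6}$$

**Step 3: its curvature.** Fix any vertex $v$ of $\Delta$, and put $\kappa_i=b_{vi}\gamma_i\gamma_v^{-1}$. Then
$$\kappa_i=1+\sum_jt_j(P_{vij}-1)b_{vj}\gamma_v^{-1}=1+\varepsilon\sum_jt_jf_{vij}+o(\varepsilon),$$
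and the estimate holds with all derivatives.

Let $\beta=\sum_it_i\kappa_i^{-1}d\kappa_i$. Since $b_{vi}$ is constant and $\sum t_i=1$, we have
$$\alpha=\gamma_v^{-1}\beta\gamma_v+\gamma_v^{-1}d\gamma_v.$$
Hence $\Omega=\gamma_v^{-1}(d\beta+\beta\wedge\beta)\gamma_v$. As $\beta=\varepsilon\sum_{i,j}f_{vij}\,t_i\,dt_j+o(\varepsilon)$, we obtain, uniformly on $\Delta$,
$$\varepsilon^{-1}\Omega\longrightarrow\omega=\sum_{i,j}f_{vij}\,dt_i\wedge dt_j.\tag{7}$$

In particular, $\omega$ does not depend on the choice of $v$. It is closed, and its integral over a triangle $[vij]$ is $f_{vij}$. Stokes' theorem on 3-simplices gives $d_af=0$. The form $\omega$ takes values in $\mathfrak{su}(2)$, where $\langle X,X'\rangle=-\frac12\operatorname{tr}XX'$. So (6) gives $\int_z\langle\omega\wedge\omega\rangle=0$.

**Step 4: comparison with the cup square.** On an oriented 4-simplex, (7) gives, for each vertex $v$,
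$$\int_\Delta\langle\omega\wedge\omega\rangle=\frac1{24}\sum_{i,j,l,m}\operatorname{sgn}(i,j,v,l,m)\,\langle f_{ijv},f_{vlm}\rangle,$$
where the sum runs over the orderings of the other four vertices. Averaging over $v$ gives the average of the cup-product formula over all $120$ orderings of $\Delta$.

Thus $\int_z\langle\omega\wedge\omega\rangle$ is the average, over all orderings of the vertices of $K$, of the cup square of $f$ evaluated on $z$. Since $f$ is a relative cocycle, every ordering gives the same number $Q_a(f)$. Hence $Q_a(f)=0$. ∎

## 6. Proof of Theorem B

**A section with zero set $R_0$.** The forms $B_a$ have constant negative index on the compact set $R_0$. So there is $\epsilon_0>0$ such that none of the forms $B_a$ with $a\in R_0$ has an eigenvalue in $[-2\epsilon_0,0)$.

For $a$ in a small invariant open neighbourhood $U\subset\mathcal A$ of $R_0$, let $E_a$ be the sum of the eigenspaces of $B_a$ with eigenvalue less than $-\epsilon_0$. This extends $E$ to an equivariant bundle over $U$. Shrink $U$ so that $U\cap R=R_0$ and the orientation of Lemma 3 extends. Define an oriented equivariant bundle and an equivariant section by
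$$\mathcal O_a=C^2(\mathfrak{su}(2))/E_a,\qquad s(a)=F(a)\bmod E_a .$$

After shrinking $U$ again, $s^{-1}(0)=R_0$. Otherwise there would be a sequence $b\to a\in R_0$ with $0\ne F(b)\in E_b$. A subsequence of $F(b)/|F(b)|$ would converge to a unit vector $f\in E_a$. Then $B_a(f)<0$, contradicting Lemma 4.

Use rational equivariant cohomology, with $H^*_{S^1}(\mathrm{pt})=\mathbb Q[\tau]$. Pulling back the equivariant Thom class of $\mathcal O$ by $s$ gives a class in
$$H^*_{S^1}(U,U\setminus R_0)\cong H^*_{S^1}(\mathcal A,\mathcal A\setminus R_0).$$
Let $\xi$ be its image in $H^*_{S^1}(\mathcal A)$.

**Localization.** The localization formula [AB] expresses $\int_{\mathcal A}\xi$ as a sum over the fixed components. Each term is the integral of $\xi$ divided by the equivariant Euler class of the normal bundle.

The class $\xi$ vanishes on the fixed components other than $Z$, since they miss $R_0$. The normal bundle of $Z$ is a product bundle, whose fibre is a sum of $n+k-1$ representations of weight $\pm1$. Therefore
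$$\int_{\mathcal A}\xi=\pm\,\tau^{-(n+k-1)}\int_Z\xi.\tag{8}$$

**The local contributions.** Over $U\cap Z$, the splitting $\mathfrak{su}(2)=\mathbb R\mathbf i\oplus\mathbb C\mathbf j$ gives $\mathcal O=\mathcal O^0\oplus\mathcal O''$. By (5):

* $\mathcal O^0=(C^2(\mathbb R)/E^0)\mathbf i$ is a constant bundle with trivial action, of rank $c_2-c-k+1=n$;
* $\mathcal O''$ is a complex bundle of weight one, of complex rank $c_2-c-e=n+k-1-e$.

Near $\mu\in R_0\cap Z$, write the points of $Z$ as $a_{uv}=\exp(x_{uv}\mathbf i)\mu_{uv}$. Here $x$ lies in the $n$-dimensional space of real 1-cochains vanishing on $J\cup T$. For different $\mu$ these charts differ by translations of the torus $Z$, so they are consistently oriented. In each chart $F(a)=(dx)\mathbf i$. Thus $s$ takes values in $\mathcal O^0$ and equals the linear map
$$\Phi(x)=(dx\bmod E^0)\,\mathbf i,$$
which is independent of $\mu$.

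The map $\Phi$ is an isomorphism. Indeed, suppose $dx\in E^0$. The untwisted form $Q-N|d\,\cdot\,|^2$ vanishes on relative coboundaries and is negative definite on $E^0$. So $dx=0$. Since $H^1(K;\mathbb R)=0$, we have $x=dy$ for an absolute 0-cochain $y$. The subcomplex $J\cup T$ is connected and contains every vertex, so $y$ is constant and $x=0$. Thus $\Phi$ is injective, and its source and target have equal dimension.

It follows that $R_0\cap Z$ is finite. By multiplicativity of Thom classes, each of its points contributes $\pm\tau^{\,n+k-1-e}$ to $\int_Z\xi$. The sign is the degree of $\Phi$, where $\mathcal O^0$ is oriented using the orientation of $\mathcal O_\mu$ and the complex orientation of $\mathcal O''_\mu$. By Lemma 3, this sign is the same for every $\mu$. So (8) becomes
$$\int_{\mathcal A}\xi=\pm\,\#(R_0\cap Z)\;\tau^{-e}.$$

The coefficient is nonzero because $\theta\in R_0\cap Z$. The left side lies in $\mathbb Q[\tau]$ because $\mathcal A$ is a closed oriented manifold. Hence $e\le0$. By (3), this is Theorem B. ∎

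## 7. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** Let $\psi$ extend $\varphi$. Theorem B with $k=1$, applied to both orientations of $W$, gives (1).

Let $r=\operatorname{rank}\pi_1(W)$. A crossed homomorphism $\pi_1(W)\to\mathbb C_\psi$ is determined by its values on $r$ generators. The principal ones form a line, since $\psi\ne1$. So $\dim_{\mathbb C}H^1(W;\mathbb C_\psi)\le r-1$. Lemma 1(a) and (3) now give
$$-1-\eta(Y,\varphi)-\sigma(Y,\varphi)=\delta(\mathbb C_\psi)\ge-2(r-1)-2=-2r.$$
Using both orientations gives the first inequality in (2). The second follows from (1). Finally, every handle decomposition has at least $r$ handles of index one. ∎

When $k=1$, formula (3) also shows that $\sigma+\eta$ is odd. A lens space has $\eta=0$ for every character. So for a lens space bounding a rational homology ball,
$$\sigma(Y,\varphi)=\pm1\quad\text{for every }\varphi\neq1\text{ that extends over the ball.}\tag{9}$$

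We also use a standard fact, as in [AGL]. Suppose $H_1(Y)$ is cyclic of order $m^2$ and $Y$ bounds a rational homology ball $W$. By duality, the kernel of $H_1(Y)\to H_1(W)$ has order $m$, so it equals $mH_1(Y)$. Since $U(1)$ is divisible, every character with $\varphi^m=1$ extends over $W$.

**Proof of Corollary C.** Choose distinct primes $p_1,\dots,p_r$. The lens space $M_i=L(p_i^2,p_i-1)$ bounds a smooth rational homology ball with one 1-handle and one 2-handle [CH]. Choose a character $\varphi_i$ of order $p_i$. By (9), we can orient $M_i$ so that $\sigma(M_i,\varphi_i)=1$.

Let $(Y,\varphi)$ be the connected sum of these pairs. By additivity, $\sigma(Y,\varphi)=r$. The group $H_1(Y)$ is cyclic of order $m^2$, where $m=p_1\cdots p_r$ is the order of $\varphi$. So $\varphi$ extends over every rational homology ball bounded by $Y$. Theorem A shows that $r$ handles of index one are needed. The boundary connected sum of the given balls has exactly $r$. ∎

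**Proof of Corollary E.** The double cover of $B^4$ branched over a locally flat slice disc is a topological rational homology ball. Apply (9) and the extension fact above. ∎

**Proof of Corollary D(1).** Let $W$ be a topological integral homology cobordism between lens spaces $M$ and $M'$. A character of $W$ that is trivial on one end is trivial, so every $\psi\neq1$ satisfies $(*)$. Theorem B with $k=2$ and $\eta=0$, applied to both orientations, gives
$$\sigma(M,\psi|_M)=\sigma(M',\psi|_{M'})\quad\text{for all }\psi.$$

It is classical that these numbers determine the lens space; here is a short proof. Identify both fundamental groups with $H_1(W)=\mathbb Z/p$. We may assume $p>2$, since otherwise there is only one oriented lens space. Put $\zeta=e^{2\pi i/p}$. Let the generator act on the two universal covers $S^3\subset\mathbb C^2$ by $(\zeta^a,\zeta^b)$ and $(\zeta^{a'},\zeta^{b'})$.

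Up to a universal sign, the signature of $M$ at the character $1\mapsto\zeta^j$ is [APS, Proposition 2.12]
$$\frac1p\sum_{l=1}^{p-1}\cot\frac{\pi la}p\,\cot\frac{\pi lb}p\,(\zeta^{jl}-1).$$
Fourier inversion gives
$$\cot\frac{\pi la}p\cot\frac{\pi lb}p=\cot\frac{\pi la'}p\cot\frac{\pi lb'}p\qquad(0<l<p).\tag{10}$$
Put $t=\zeta^l$ and clear denominators to get
$$(t^a+t^b)(1+t^{a'+b'})=(t^{a'}+t^{b'})(1+t^{a+b}).$$
This also holds at $t=1$, so it holds in $\mathbb Z[t]/(t^p-1)$. The monomial $t^a$ must occur on the right. Hence, modulo $p$, one of $a\equiv a'$, $a\equiv b'$, $b\equiv-a'$, $b\equiv-b'$ holds.

Swapping the entries of a pair, or negating both, changes neither the oriented lens space nor (10). So we may assume $a\equiv a'$. Since $\cot(\pi a/p)\ne0$, equation (10) with $l=1$ gives $b\equiv b'$. The converse is immediate. ∎

**Proof of Corollary D(2).** We use the standard reduction to homology cobordism (compare [GL]). Put $M=L(p,q)$ and $M'=L(p',q')$. Suppose $Y=M\#M'$ splits $S^4$ into $W_1$ and $W_2$.

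By Mayer–Vietoris and Alexander duality, the $W_i$ are rational homology balls with $H_2(W_i)=0$, and
$$H_1(Y)\cong H_1(W_1)\oplus H_1(W_2),\qquad H_1(W_1)\cong H_1(W_2).$$
Thus $p=p'$. The kernels of the two maps $H_1(Y)\to H_1(W_i)$ are complementary cyclic subgroups of order $p$ in $H_1(M)\oplus H_1(M')=(\mathbb Z/p)^2$.

Let $(x,y)$ generate either kernel. The linking form vanishes on that kernel, so $ux^2+u'y^2\equiv0\pmod p$ for some units $u,u'$. No prime factor of $p$ divides both $x$ and $y$, so both are units. If $p$ were even, both kernels would reduce modulo $2$ to the span of $(1,1)$, and they could not be complementary. So $p$ is odd.

Since $x$ and $y$ are units, both $H_1(M)$ and $H_1(M')$ map isomorphically to $H_1(W_1)$. Attaching a 3-handle to $W_1$ along the connected-sum sphere therefore gives an integral homology cobordism from $-M$ to $M'$. Part (1) gives $M'\cong-M$.

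Conversely, for odd $p$ the punctured lens space embeds smoothly in $S^4$ [Z]. The boundary of its regular neighbourhood is $M\#-M$. ∎

## References

[AB] M. Atiyah, R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984).

[ADHLP] P. Aceto, A. Daemi, J. Hom, T. Lidman, J. Park, *Handle decomposition complexity and representation spaces*, arXiv:2210.06607.

[AGL] P. Aceto, M. Golla, A. G. Lecuona, *Handle decompositions of rational homology balls and Casson–Gordon invariants*, arXiv:1610.10032.

[APS] M. Atiyah, V. Patodi, I. Singer, *Spectral asymmetry and Riemannian geometry II*, Math. Proc. Cambridge Philos. Soc. 78 (1975).

[BJ] D. Borisov, D. Joyce, *Virtual fundamental classes for moduli spaces of sheaves on Calabi–Yau four-folds*, Geom. Topol. 21 (2017).

[CG] A. Casson, C. Gordon, *Cobordism of classical knots*, in À la recherche de la topologie perdue, Progr. Math. 62 (1986).

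[CH] A. Casson, J. Harer, *Some homology lens spaces which bound rational homology balls*, Pacific J. Math. 96 (1981).

[D] S. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

[DW] M. Doig, S. Wehrli, *A combinatorial proof of the homology cobordism classification of lens spaces*, arXiv:1505.06970.

[EL] M. Eisermann, C. Lamm, *For which triangles is Pick's formula almost correct?*, Experiment. Math. 18 (2009).

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[FS] R. Fintushel, R. Stern, *Rational homology cobordisms of spherical space forms*, Topology 26 (1987).

[GL] P. Gilmer, C. Livingston, *On embedding 3-manifolds in 4-space*, Topology 22 (1983).

[L] P. Lisca, *Lens spaces, rational balls and the ribbon conjecture*, Geom. Topol. 11 (2007).

[Ma] G. Matić, *SO(3)-connections and rational homology cobordisms*, J. Differential Geom. 28 (1988).

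[Mi] A. N. Miller, *A note on the topological sliceness of some 2-bridge knots*, arXiv:1507.01616.

[R] D. Ruberman, *Rational homology cobordisms of rational space forms*, Topology 27 (1988).

[We] J. West, *Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk*, Ann. of Math. 106 (1977).

[Z] E. C. Zeeman, *Twisting spun knots*, Trans. Amer. Math. Soc. 115 (1965).
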